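\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\bez}{\nopagebreak\hspace*{\fill}$\Box$\par\vspace{1ex}}
\newenvironment{proof}{\par\vspace{1ex}\noindent{\bf Proof.}\ }{\bez}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newtheorem{Cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cs}{{\cal S}}
\newcommand{\cw}{{\cal W}}
\newcommand{\ca}{{\cal A}}
\newcommand{\crr}{{\cal R}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\ov}{\overline}
\newcommand{\va}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title{Characterizing eigenvalue groups\\ of non-singular actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
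\maketitle

\begin{abstract}
We determine which subgroups of the dual of a second countable locally
compact Abelian group $G$ are groups of $L^\infty$-eigenvalues of ergodic
non-singular $G$-actions. They are exactly the groups
$$\Bigl\{\chi\in\hG:\ \sum_{j}a_j|1-\chi(g_j)|^2<\infty\Bigr\},
\qquad a_j\geq0,\ g_j\in G.$$
This gives the range of Connes' invariant $T(M)$ on factors with separable
predual: every value is attained by an infinite tensor product of
$2\times2$ matrix algebras. We also construct a $\sigma$-compact,
Polishable, saturated subgroup of the circle which is not an eigenvalue
group.
\end{abstract}

\section*{Introduction}
The eigenvalues of an ergodic probability preserving automorphism form a
countable subgroup of the circle, and every countable subgroup occurs. When
the measure is only quasi-invariant, the group of $L^\infty$-eigenvalues can
be uncountable \cite{Os}, \cite{Aa}. The problem then is to decide which
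subgroups occur. It makes sense for actions of any second countable locally
compact Abelian (LCA) group $G$. For $G=\R$ it is the problem of the range
of the invariant $T(M)$, introduced by Connes in 1973 \cite{Co}, on factors
with separable predual\footnote{The group $T(M)$ is the eigenvalue group of
the flow of weights of $M$ \cite{Co-Ta}, and every ergodic flow is a flow of
weights \cite{Kr}.}.

Several necessary conditions are known, from the work of Moore and Schmidt
\cite{Mo-Sc}, M\'ela \cite{Me}, Aaronson and Nadkarni \cite{Aa-Na} and Host,
M\'ela and Parreau \cite{Ho-Me-Pa}; see also \cite{Na}. An eigenvalue group
is $\sigma$-compact, it carries a finer Polish group topology defined by a
positive definite function, and it is saturated. In the other direction,
constructions of product type give the so-called $H_2$-{\em groups}
\beq\label{H2}
\La=\{\chi\in\hG:\ \psi(\chi)<\infty\},\qquad
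\psi(\chi)=\sum_{j\geq1}a_j|1-\chi(g_j)|^2,
\eeq
where $a_j\geq0$ and $g_j\in G$. Formulas of this kind are known for
infinite tensor products \cite{Co}, \cite{Gi-Sk-Wo}, for towers over
odometers \cite{Os}, \cite{Ho-Me-Pa} and for rank one automorphisms
\cite{Ch-Na}. These computations use independence, which a general system
does not have: many ergodic flows do not come from infinite tensor products
\cite{Co-Wo1}. Criteria valid for general towers, such as those of
\cite{Du-Fr-Ma}, involve unknown correcting phases which depend on $\chi$.
To our knowledge, no description of the class of eigenvalue groups has been
given, even for $G=\Z$.

In the present paper we prove that {\em the eigenvalue groups of ergodic
non-singular $G$-actions are exactly the $H_2$-groups}
(Theorem~\ref{main}).

The form of our argument parallels the work of Lema\'nczyk and Parreau on Rokhlin
cocycles \cite{Le-Pa}. They decompose a skew product into weighted operators
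indexed by $\chi\in\hG$. They also turn the positive definite functions
which approximate the indicator of an eigenvalue group into Markov
operators, whose limit is a conditional expectation. We attach
weights to the conditional expectations along finite pieces of orbits. The
result is a family of commuting weighted projections, whose coefficients are
positive definite functions of $\chi$ approximating the indicator in
question. The main step is a choice of coordinates, the same for all
$\chi$, in which these functions multiply.

This choice is a variant of the representation of ergodic actions by
matrix-valued random walks and Markov odometers \cite{Co-Wo2},
\cite{El-Gi}, \cite{Do-Ha}. The terms of the resulting series are close to
the ``structure constants'' which Dolgopyat and Sarig \cite{Do-Sa} attach to
additive functionals of uniformly elliptic Markov chains.

As consequences we obtain the range of Connes' invariant, a formula for the
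group of quasi-invariance of an ergodic measure, and an explicit form of the
canonical factor of \cite{Le-Pa}. We then show that the necessary conditions
listed above are not sufficient, even when taken together. A last example
shows that a transformation without non-trivial eigenvalues may still have a
non-trivial isometric factor.

\section{Preliminaries}
Throughout, $G$ is a second countable LCA group, written additively, and
$\T=\{z\in\mathbb{C}:|z|=1\}$. Measure spaces are standard, and null sets
are neglected.

\subsection{Eigenvalue groups and $H_2$-groups}
Let $\cw=(W_g)_{g\in G}$ be an ergodic non-singular action on $(Z,m)$. Its
{\em eigenvalue group} $e(\cw)$ consists of the $\chi\in\hG$ for which some
measurable $f:Z\to\T$ satisfies $f\circ W_g=\chi(g)f$ for each $g\in G$. The
map $g\mapsto f\circ W_g$ is continuous in measure. Hence both ergodicity
and the eigenvalue equation can be tested on a dense subgroup of $G$.

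In~(\ref{H2}) the $g_j$ need not be distinct. The function $\psi$ is lower
semicontinuous and $\sqrt{\psi}$ is subadditive, so $\La$ is a
$\sigma$-compact subgroup of $\hG$.

\subsection{Cocycles of equivalence relations}\label{cocycles}
Let $\crr$ be an ergodic measure preserving equivalence relation with
countable classes on $(X,\mu)$. A {\em cocycle} is a measurable map
$c:\crr\to G$ such that $c(x,x'')=c(x,x')+c(x',x'')$. We set
$$
\La_c=\{\chi\in\hG:\ \chi(c(x,x'))=f(x)\ov{f(x')}
\mbox{ for some measurable }f:X\to\T\}.
$$
This group is unchanged if $c$ is replaced by a {\em cohomologous} cocycle
$c(x,x')+u(x)-u(x')$, where $u:X\to G$ is measurable. If $\crr$ is the orbit
relation of an aperiodic automorphism $T$, then $c$ is determined by the
function $\va(x)=c(x,Tx)$, which can be arbitrary, and we write $\La_\va$
for $\La_c$.

Consider the functions on $X\times G$ which are invariant under the relation
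$(x,g)\sim(x',g+c(x,x'))$. Translations of the second coordinate act on them
ergodically, and this defines the {\em Mackey action} of $c$. Its
eigenfunctions are the invariant functions of the form $\chi(g)f(x)$, so its
eigenvalue group is $\La_c$.

Given finite sets $\Omega_k$, $k\geq1$, with at least two elements each, we
give $\Omega=\prod_k\Omega_k$ the product $\mu$ of the uniform measures. Two
points are equivalent for the {\em tail relation} if they differ in finitely
many coordinates. This is an ergodic orbit relation of a countable Abelian
group.

\begin{Th}[\cite{Dy}, \cite{Co-Fe-We}]\label{dye}
Let a countable Abelian group act ergodically on a non-atomic
$\sigma$-finite measure space, preserving the measure. The restriction of
its orbit relation to a set of finite positive measure, with normalized
measure, is isomorphic to the tail relation of $\{0,1\}^{\N}$.\bez
\end{Th}

\subsection{Saturated subgroups and canonical factors}
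A Borel subgroup $\La\subset\hG$ is {\em saturated} if, for every finite
positive measure $\tau$ on $\hG$, the function $1_\La$ lies in the closed
convex hull in $L^1(\tau)$ of the functions $\chi\mapsto\chi(g)$, $g\in G$.
By \cite{Ho-Me-Pa}, this is equivalent to the original definition, and every
$\La_\va$ is saturated.

Let $\cs=(S_g)_{g\in G}$ be a probability preserving action on $(Y,\nu)$. We
write $\sigma_f$ for the spectral measure of $f\in L^2(\nu)$, and $H_\La$
for the space of those $f$ for which $\sigma_f$ is concentrated on $\La$.
The {\em Rokhlin extension} of an ergodic probability preserving $T$ is
$T_{\va,\cs}(x,y)=(Tx,S_{\va(x)}y)$.

\begin{Th}[\cite{Le-Pa}, \cite{Le-Le}]\label{LP}
If $\La$ is saturated, then $H_\La=L^2(\ca_\La)$ for a factor $\ca_\La$ of
$\cs$. The extension $T_{\va,\cs}$ is ergodic if and only if
$\ca_{\La_\va}$ is trivial.\bez
\end{Th}

\section{Tools}
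We first reduce the problem to cocycles of a tail relation. We then put such
a cocycle in a normal form and introduce the projections which detect
$\La_c$.

\subsection{From non-singular actions to cocycles}
The next lemma follows from the realization of amenable actions as Mackey
actions \cite{Go-Si}. We include a direct argument.

\begin{Lemma}\label{reduction}
For each ergodic non-singular $G$-action $\cw$ there is a cocycle $c$ of the
tail relation of $\{0,1\}^{\N}$ such that $\La_c=e(\cw)$.
\end{Lemma}
\begin{proof}
Fix a countable dense subgroup $D\subset G$. Let $Q$ be a transformation of
$(Z_1,m_1)$ of type ${\rm III}_1$. This means that its Maharam extension
$$\widetilde Q(z_1,s)=(Qz_1,s-\log Q'(z_1))$$
on $(Z_1\times\R,m_1\otimes e^sds)$ is conservative and ergodic; here primes
denote Radon--Nikodym derivatives. Let $B$ be the Bernoulli shift of
$D\times\Z$ on $[0,1]^{D\times\Z}$. The formula
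$$
(d,n)(z,z_1,s,b)=
\bigl(W_dz,\ Q^nz_1,\ s-\log W_d'(z)-\log(Q^n)'(z_1),\ B_{(d,n)}b\bigr)
$$
defines a free action of $D\times\Z$ which preserves the $\sigma$-finite
product measure.

The element $(0,1)$ acts as ${\rm Id}\times\widetilde Q\times B_{(0,1)}$.
Since $B_{(0,1)}$ is mixing, $\widetilde Q\times B_{(0,1)}$ is ergodic
\cite{Fu-We}. So a function invariant under $(0,1)$ depends on $z$ alone. It
follows that the action is ergodic, and that the equations
$F\circ(d,n)=\chi(d)F$ have a common solution of modulus one if and only if
$\chi\in e(\cw)$. In other words, the cocycle $c(x,(d,n)x)=d$ of the orbit
relation satisfies $\La_c=e(\cw)$.

Restrict $c$ to a set $X$ of finite positive measure. This does not change
$\La_c$. Indeed, choose measurably a point $r(x)\in X$ in the orbit of each
$x$; then a transfer function $f$ on $X$ extends by
$f(x)=\chi(c(x,r(x)))f(r(x))$. Theorem~\ref{dye} completes the proof.
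\end{proof}

\subsection{Nearest neighbour cocycles}
Functions $h_k:\Omega_k\times\Omega_{k+1}\to G$, $k\geq1$, define a cocycle
of the tail relation of $\Omega$ by
\beq\label{nn}
c(\om,\om')=\sum_{k\geq1}
\bigl(h_k(\om_k,\om_{k+1})-h_k(\om'_k,\om'_{k+1})\bigr),
\eeq
where only finitely many terms are non-zero. We call it a {\em nearest
neighbour cocycle}.

\begin{Prop}\label{normal}
Let $c$ be a $G$-valued cocycle of the tail relation of $\{0,1\}^{\N}$.
After a suitable grouping of the coordinates into consecutive finite blocks,
$c$ is cohomologous to a nearest neighbour cocycle.
\end{Prop}
\begin{proof}
Let $\|g\|$ be the distance from $g$ to $0$ in a complete invariant metric
on $G$. Denote by $\theta_Nx$ the point obtained from $x$ by replacing its
first $N$ coordinates by zeros. Put $N_0=0$ and $N_1=1$. Once $N_{k-1}<N_k$
are chosen, set
$$d_k(x)=c(\theta_{N_{k-1}}x,\theta_{N_k}x).$$
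This is a measurable function of the coordinates $x_i$, $i>N_{k-1}$. Hence
it is a limit in measure of functions of finitely many of them. Choose
$N_{k+1}>N_k$ and a function $h_k$ of the coordinates $x_i$,
$N_{k-1}<i\leq N_{k+1}$, so that
$$\mu\{\|d_k-h_k\|>2^{-k}\}<2^{-k}.$$
Put $\om_k=(x_i)_{N_{k-1}<i\leq N_k}$. Then $h_k$ is a function of
$(\om_k,\om_{k+1})$. By the Borel--Cantelli lemma, the series
$u=\sum_k(d_k-h_k)$ converges almost everywhere.

Suppose that $x$ and $x'$ agree beyond $N_n$. Then
$\theta_{N_n}x=\theta_{N_n}x'$, so
$$
c(x,x')=c(x,\theta_{N_n}x)-c(x',\theta_{N_n}x')
=\sum_{k\leq n}\bigl(d_k(x)-d_k(x')\bigr).
$$
For $k>n$, each of $d_k$ and $h_k$ takes the same value at $x$ and at $x'$.
Therefore $c(x,x')$ is the sum of the expression~(\ref{nn}) and of
$u(x)-u(x')$.
\end{proof}

\subsection{Weighted projections}\label{weighted}
Let $c$ be any cocycle of the tail relation of $\Omega=\prod_k\Omega_k$. For
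a finite set $I\subset\N$ and $\om,\zeta\in\Omega$, let $\om^{I,\zeta}$ be
the point which agrees with $\zeta$ on $I$ and with $\om$ elsewhere. For
$\chi\in\hG$ we define an operator on $L^2(\Omega,\mu)$ by
$$
P_I^\chi f(\om)=\int_\Omega\chi\bigl(c(\om,\om^{I,\zeta})\bigr)
f(\om^{I,\zeta})\,d\mu(\zeta).
$$
For $\chi=1$ this is the conditional expectation $E_I$ with respect to the
coordinates outside $I$. We also set
\beq\label{Phi}
\Phi_I(\chi)=\langle P_I^\chi1,1\rangle
=\iint\chi\bigl(c(\om,\om^{I,\zeta})\bigr)\,d\mu(\om)\,d\mu(\zeta),
\qquad\Phi_k=\Phi_{\{k\}}.
\eeq
Each $\Phi_I$ is a continuous positive definite function on $\hG$.

\begin{Remark}\em
Given $\cs$, consider the operator on $L^2(\Omega\times Y)$ which sends $F$
to $\int F(\om^{I,\zeta},S_{c(\om,\om^{I,\zeta})}y)\,d\mu(\zeta)$. It is a
Markov idempotent. In the spectral representation of $\cs$ it acts on the
fibre over $\chi$ as $P_I^\chi$. Thus the $P_I^\chi$ play for it the role
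which the weighted unitary operators of \cite{Le-Pa} play for $T_{\va,\cs}$.
\end{Remark}

\begin{Lemma}\label{proj}
The operator $P_I^\chi$ is the orthogonal projection onto the space of those
$f$ for which
\beq\label{eq}
f(\om)=\chi(c(\om,\om'))f(\om')
\eeq
whenever $\om$ and $\om'$ agree outside $I$. Moreover,
$P_I^\chi P_J^\chi=P_{I\cup J}^\chi$ and
\beq\label{ES}
0\leq\Phi_I\leq1,\qquad 1-\Phi_I\leq\sum_{k\in I}(1-\Phi_k).
\eeq
\end{Lemma}
\begin{proof}
Fix $\zeta_0\in\Omega$ and a finite set $K\supset I\cup J$, and put
$w(\om)=\chi(c(\om,\om^{K,\zeta_0}))$. If $\om$ and $\om'$ agree outside
$K$, then $\chi(c(\om,\om'))=w(\om)\ov{w(\om')}$. Hence
$P_L^\chi f=w\,E_L(\ov wf)$ for every $L\subset K$. The first two assertions
now follow from the corresponding facts for $E_I$ and $E_J$. Finally,
commuting orthogonal projections $P_k$ satisfy
${\rm Id}-\prod_kP_k\leq\sum_k({\rm Id}-P_k)$, which
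gives~(\ref{ES})\footnote{This is the usual proof of the Efron--Stein
inequality.}.
\end{proof}

The next lemma shows how the functions $\Phi_I$ approximate $1_{\La_c}$. We
write $(m,n]$ for $\{m+1,\ldots,n\}$.

\begin{Lemma}\label{detect}
{\rm(i)} If $\chi\in\La_c$, then the infimum of $\Phi_I(\chi)$ over all
finite $I\subset(m,\infty)$ tends to $1$ as $m\to\infty$.

{\rm(ii)} If $\inf_n\Phi_{(m,n]}(\chi)>0$ for some $m$, then $\chi\in\La_c$.
\end{Lemma}
\begin{proof}
(i) Let $f$ be a transfer function for $\chi\circ c$. Then
$P_I^\chi1=f\,E_I\ov f$. For $I\subset(m,\infty)$ we get
$$
\Phi_I(\chi)=\|E_I\ov f\|^2\geq\|E(\ov f\mid\om_1,\ldots,\om_m)\|^2,
$$
and the right-hand side tends to $\|f\|^2=1$.

(ii) By Lemma~\ref{proj}, the projections $P^\chi_{(m,n]}$ decrease with
$n$, so they converge strongly to a projection $P$. The function $v=P1$ is
non-zero, because $\|v\|^2=\lim_n\Phi_{(m,n]}(\chi)$. It
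satisfies~(\ref{eq}) whenever $\om$ and $\om'$ are equivalent and have the
same first $m$ coordinates. By the zero-one law, $|v|$ depends only on these
$m$ coordinates.

Choose a word of length $m$ on whose cylinder $|v|\neq0$. Let $r(\om)$ be
$\om$ with its first $m$ coordinates replaced by this word, and put
$$f(\om)=\chi\bigl(c(\om,r(\om))\bigr)\,\frac{v(r(\om))}{|v(r(\om))|}.$$
For equivalent $\om$ and $\om'$ we apply~(\ref{eq}) to $v$ and the pair
$r(\om)$, $r(\om')$. This yields
$$
f(\om)\ov{f(\om')}=
\chi\bigl(c(\om,r(\om))+c(r(\om),r(\om'))-c(\om',r(\om'))\bigr)
=\chi(c(\om,\om')),
$$
so $\chi\in\La_c$.
\end{proof}

\section{Description of eigenvalue groups and consequences}
We now combine the normal form with the weighted projections. The remaining
subsections are independent of one another.

\subsection{Eigenvalue groups are $H_2$-groups}\label{description}
Assume that $c$ is the nearest neighbour cocycle~(\ref{nn}). On
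$(\Omega\times\Omega,\mu\otimes\mu)$ consider the $G$-valued random
variables $\Gamma_k=c(\om,\om^{\{k\},\zeta})$. Explicitly,
\begin{multline*}
\Gamma_k=h_{k-1}(\om_{k-1},\om_k)+h_k(\om_k,\om_{k+1})\\
-h_{k-1}(\om_{k-1},\zeta_k)-h_k(\zeta_k,\om_{k+1}),
\end{multline*}
where the terms with $h_0$ are omitted. Each $\Gamma_k$ has a finitely
supported law $\rho_k$. Since $\Phi_k$ is real, (\ref{Phi}) gives
\beq\label{term}
1-\Phi_k(\chi)=\frac12\sum_{g\in G}\rho_k(\{g\})\,|1-\chi(g)|^2.
\eeq

Let $I$ be a finite set contained in one residue class modulo $3$. No $h_k$
involves two coordinates from $I$, so
$c(\om,\om^{I,\zeta})=\sum_{k\in I}\Gamma_k$. The variable $\Gamma_k$
depends only on $\om_{k-1}$, $\om_k$, $\om_{k+1}$ and $\zeta_k$. Hence the
$\Gamma_k$, $k\in I$, are independent, and
\beq\label{mult}
\Phi_I=\prod_{k\in I}\Phi_k.
\eeq

\begin{Prop}\label{series}
For a nearest neighbour cocycle $c$,
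$$\La_c=\Bigl\{\chi\in\hG:\ \sum_{k\geq1}(1-\Phi_k(\chi))<\infty\Bigr\}.$$
In particular, $\La_c$ is an $H_2$-group.
\end{Prop}
\begin{proof}
If the series converges, choose $m$ so that its tail beyond $m$ is at most
$1/2$. By~(\ref{ES}), $\Phi_{(m,n]}(\chi)\geq1/2$ for all $n$. Then
$\chi\in\La_c$ by Lemma~\ref{detect}(ii).

Conversely, let $\chi\in\La_c$. By Lemma~\ref{detect}(i), there is $m$ such
that $\Phi_I(\chi)\geq1/2$ for all finite $I\subset(m,\infty)$. If such an
$I$ lies in one residue class modulo $3$, then~(\ref{mult}) gives
$$
\frac12\leq\prod_{k\in I}\Phi_k(\chi)\leq
\exp\Bigl(-\sum_{k\in I}(1-\Phi_k(\chi))\Bigr).
$$
Adding up over the three classes, we obtain
$\sum_{k>m}(1-\Phi_k(\chi))\leq3\log2$. The last assertion follows
from~(\ref{term}).
\end{proof}

\begin{Th}\label{main}
Let $T$ be an ergodic automorphism of a non-atomic standard probability
space. For a subgroup $\La\subset\hG$ the following are equivalent:
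\begin{itemize}
\item[\rm(a)] $\La=e(\cw)$ for some ergodic non-singular $G$-action $\cw$;
\item[\rm(b)] $\La$ is an $H_2$-group;
\item[\rm(c)] $\La=\La_\va$ for some $G$-valued cocycle $\va$ of $T$.
\end{itemize}
\end{Th}
\begin{proof}
(a)$\Rightarrow$(b) follows from Lemma~\ref{reduction} and
Propositions~\ref{normal} and~\ref{series}. For (c)$\Rightarrow$(a), take
the Mackey action.

(b)$\Rightarrow$(c) is the classical product construction. Let $\La$ be
given by~(\ref{H2}). We discard zero weights, split large ones and add
terms with $g_j=0$. In this way we may assume that $0<a_k\leq1/2$ for all
$k\geq1$. Put $q_k=\lfloor1/a_k\rfloor\geq2$ and
$\Omega_k=\{0,\ldots,q_k-1\}$. Let $h_k=g_k$ when $\om_k=0$, and $h_k=0$
otherwise. For the cocycle~(\ref{nn}), formula~(\ref{term}) reads
$$
1-\Phi_k(\chi)=\frac{q_k-1}{q_k^2}\,|1-\chi(g_k)|^2,\qquad\mbox{where}\quad
\frac{a_k}2\leq\frac{q_k-1}{q_k^2}\leq2a_k.
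$$
So $\La_c=\La$ by Proposition~\ref{series}. By Theorem~\ref{dye}, the tail
relation of $\Omega$ is isomorphic to the orbit relation of $T$, and we
transport $c$ to the latter.
\end{proof}

\begin{Remark}\em
The cocycle constructed last is of product type. So every ergodic
non-singular action has the same eigenvalues as the Poisson boundary, in the
sense of \cite{Co-Wo2}, of a random walk on $G$ with independent two-valued
steps.
\end{Remark}

\subsection{The range of Connes' invariant}
For a factor $M$ with separable predual, $T(M)$ is the set of $t\in\R$ for
which the modular automorphism $\sigma_t$ of a faithful normal state is
inner. We use two known facts. First, $T(M)$ is the eigenvalue group of the
flow of weights of $M$, which is an ergodic non-singular flow
(\cite{Co-Ta}, \cite[Chapter XII]{Ta}). Second, for an infinite tensor
product of matrix algebras with respect to states having eigenvalues
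$(\lambda_{i,l})_l$, one has $t\in T(M)$ if and only if
$\sum_i(1-|\sum_l\lambda_{i,l}^{1+\sqrt{-1}\,t}|)<\infty$
\cite[Section 1.3]{Co}.

Write $\kappa_t(s)=2-2\cos st$. Given numbers $s_i\geq0$, let $M(s_i)$ be
the infinite tensor product of $2\times2$ matrix algebras in which the
$i$-th state has eigenvalues in the ratio $1:e^{-s_i}$. The second fact
gives
\beq\label{itpfi}
T(M(s_i))=\Bigl\{t\in\R:\ \sum_ie^{-s_i}\kappa_t(s_i)<\infty\Bigr\}.
\eeq

\begin{Cor}\label{connes}
For a subgroup $\La\subset\R$ the following are equivalent:
\begin{itemize}
\item[\rm(a)] $\La=T(M)$ for some factor $M$ with separable predual;
\item[\rm(b)] $\La=\{t:\sum_ja_j(1-\cos g_jt)<\infty\}$ for some $a_j\geq0$
and $g_j\in\R$;
\item[\rm(c)] $\La=T(M(s_i))$ for some sequence $(s_i)$.
\end{itemize}
\end{Cor}
\begin{proof}
(a)$\Rightarrow$(b) follows from Theorem~\ref{main}, and
(c)$\Rightarrow$(a) is trivial. Assume (b). If $\La=t_0\Z$ with $t_0>0$,
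take $s_i=2\pi/t_0$. If $\La=\{0\}$, let $s_i$ alternate between $1$ and
$\sqrt2$.

Suppose now that $\La$ is not discrete. Put $\tau=\sum_ja_j\delta_{|g_j|}$,
so that $\La=\{t:\int\kappa_t\,d\tau<\infty\}$. Given $N$, there is
$t\in\La$ with $0<t\leq\pi/N$, and then $\kappa_t(s)\geq(2st/\pi)^2$ on
$[0,N]$. Hence $\int_{[0,N]}s^2d\tau<\infty$ for all $N$. So $[0,1)$
contributes a finite amount to every $\int\kappa_t\,d\tau$, and $\tau$ is
finite on $[n,n+1)$ for each $n\geq1$.

Cut $\tau|_{[n,n+1)}$ from left to right into pieces of mass $e^{-n}$,
splitting atoms if necessary. A remainder of mass less than $e^{-n}$ is
left. The pieces are carried by intervals of $[n,n+1]$ with disjoint
interiors; choose a point $s_{n,l}$ in the $l$-th interval. The function
$\kappa_t$ is bounded by $4$ and is $2|t|$-Lipschitz, so
$$
\Bigl|\int_{[n,n+1)}\kappa_t\,d\tau-e^{-n}\sum_l\kappa_t(s_{n,l})\Bigr|
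\leq(2|t|+4)e^{-n}.
$$
These errors are summable, and $e^{-n-1}\leq e^{-s_{n,l}}\leq e^{-n}$. Let
$(s_i)$ list all the $s_{n,l}$, completed by zeros if they are finite in
number. By~(\ref{itpfi}), $T(M(s_i))=\La$.
\end{proof}

\subsection{Groups of quasi-invariance}
For a probability measure $\sigma$ on $\hG$, put
$H(\sigma)=\{\chi:\delta_\chi*\sigma\sim\sigma\}$. Call $\sigma$ {\em
ergodic} if the only functions in $L^\infty(\sigma)$ fixed by all
translations from $H(\sigma)$ are the constants. The link between
$H(\sigma)$ and eigenvalue groups goes back to \cite{Aa-Na} and
\cite{Ho-Me-Pa}. We recall it in the form we need.

On $L^2(\sigma)$, let $V_g$ be the multiplication by $\xi\mapsto\xi(g)$. For
$\chi\in H(\sigma)$, let $U_\chi$ be the unitary operator induced by the
translation $\xi\mapsto\chi\xi$. Then $V_g^{-1}U_\chi V_g=\chi(g)U_\chi$. So
conjugation by the $V_g$ defines a continuous action of $G$ on the Abelian
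von Neumann algebra generated by the $U_\chi$. It is given by a non-singular
action $\cw$, and $H(\sigma)\subset e(\cw)$.

A fixed element of this algebra commutes with all $V_g$, so it is a
multiplication operator. It also commutes with all $U_\chi$. Hence $\cw$ is
ergodic whenever $\sigma$ is. Finally, a unitary eigenfunction for
$\chi\in e(\cw)$ conjugates $(V_g)$ to $(\chi(g)V_g)$, which forces
$\chi\in H(\sigma)$. Thus $H(\sigma)=e(\cw)$, and Theorem~\ref{main} yields
the following.

\begin{Cor}
If $\sigma$ is an ergodic probability measure on $\hG$, then $H(\sigma)$ is
an $H_2$-group.\bez
\end{Cor}

\subsection{The canonical factor of a Rokhlin extension}
Let $T$ be as in Theorem~\ref{main} and let $\va$ be a cocycle of $T$. Put
it in the form of Proposition~\ref{normal}, and take $\rho_k$ and $\Phi_k$
from Section~\ref{description}. By Proposition~\ref{series},
$$
\lim_{m\to\infty}\ \lim_{n\to\infty}\ \prod_{m<k\leq n}\Phi_k(\chi)
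=1_{\La_\va}(\chi)\qquad\mbox{for every }\chi\in\hG.
$$
Given $\cs$, the Markov operator $M_kf=\int f\circ S_g\,d\rho_k(g)$
corresponds to the multiplication by $\Phi_k$. Define the {\em energy} of
$f\in L^2(\nu)$ by
$$
{\cal E}(f)=\sum_k\int\|f\circ S_g-f\|^2\,d\rho_k(g)
=2\int\sum_k(1-\Phi_k)\,d\sigma_f.
$$
A function of finite energy belongs to $H_{\La_\va}$. Conversely, each
$f\in H_{\La_\va}$ is the limit of its spectral projections on the sets
$\{\sum_k(1-\Phi_k)\leq n\}$, and these have finite energy. Dominated
convergence and Theorem~\ref{LP} now give the next result, in which the
measures $\rho_k$ do not depend on $\cs$.

\begin{Cor}
For every probability preserving $G$-action $\cs$,
$$E(\cdot\mid\ca_{\La_\va})=\lim_{m\to\infty}\ \lim_{n\to\infty}
M_{m+1}\cdots M_n$$
in the strong operator topology. The functions of finite energy are dense in
$L^2(\ca_{\La_\va})$. In particular, $T_{\va,\cs}$ is ergodic if and only if
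every function of finite energy is constant.\bez
\end{Cor}

\subsection{A saturated group which is not an eigenvalue group}
Theorem~\ref{main} imposes the following asymptotic additivity on every
eigenvalue group.

\begin{Lemma}\label{add}
Let $\psi$ be as in~(\ref{H2}). If $\psi(\chi)<\infty$, $\chi_n\to1$ in
$\hG$ and $\sup_n\psi(\chi_n)<\infty$, then
$\psi(\chi\chi_n)-\psi(\chi)-\psi(\chi_n)\to0$.
\end{Lemma}
\begin{proof}
Put $b(\chi)=(\sqrt{a_j}(\chi(g_j)-1))_j\in\ell^2$. Then
$\psi(\chi\chi_n)=\|b(\chi)-b(\ov{\chi}_n)\|^2$. The sequence
$b(\ov\chi_n)$ is bounded and tends to $0$ coordinatewise, hence weakly.
\end{proof}

Take $G=\Z$, identify $\hG$ with $\R/\Z$, and write
${\bf e}(t)=e^{2\pi it}$. Put $N_j=2^{j^2}$ for $j\geq0$. Split
$\{0,1,2,\ldots\}$ into infinite sets $J_1,J_2,\ldots$, and set
$$
p(t)=\sum_{k\geq1}\Bigl(\sum_{j\in J_k}|{\bf e}(N_jt)-1|^2\Bigr)^{1/2},
\qquad\La_*=\{t:\ p(t)<\infty\}.
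$$

\begin{Prop}
The group $\La_*$ is $\sigma$-compact and saturated. It is a Polish group
for the metric $p(t-t')$, and $e^{-p}$ is positive definite. However,
$\La_*$ is not the eigenvalue group of any ergodic non-singular
transformation.
\end{Prop}
\begin{proof}
The function $p$ is subadditive and lower semicontinuous, so $\La_*$ is a
$\sigma$-compact group. The map $t\mapsto({\bf e}(N_jt)-1)_j$ embeds it
isometrically in the separable Banach space $\ell^1(\ell^2)$. The image is
closed because $N_0=1$. So $\La_*$ is Polish.

Let $p_n$ be defined like $p$, using only the indices $j\leq n$. It is
continuous and negative definite, since square roots of non-negative
negative definite functions are negative definite. By Schoenberg's theorem,
$e^{-sp_n}$ is positive definite for $s>0$. Letting $n\to\infty$ and then
$s\to0$, we see that $e^{-p}$ is positive definite and that $\La_*$ is
saturated.

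Suppose that $\La_*$ is an eigenvalue group. By Theorem~\ref{main},
$\La_*=\{\psi<\infty\}$ with $\psi$ as in~(\ref{H2}). The closed sets
$\{\psi\leq n\}$ cover the Polish group $\La_*$, so one of them contains a
ball. As $\sqrt\psi$ is subadditive, there are $0<\eta<1$ and $C$ such that
\beq\label{baire}
p(t)\leq\eta\ \Longrightarrow\ \psi(t)\leq C.
\eeq
We claim that, with $C'=128C/\eta^2$, for each $k$ and each
$\delta\leq\eta/8$ which is a power of $2$,
\beq\label{claim}
L:=\liminf_{j\to\infty,\ j\in J_k}\psi(\delta/N_j)\leq C'\delta^2.
\eeq
Indeed, for large $j$ consider the sequence
$({\bf e}(N_i\delta/N_j)-1)_i$. Its terms with $i>j$ vanish, and its $j$-th
term has modulus at most $2\pi\delta$. The moduli of the other terms have a
sum which tends to $0$ as $j\to\infty$. Put
$R=\lfloor(\eta/8\delta)^2\rfloor\geq1$. If $t$ is a sum of at most $R$
numbers $\delta/N_j$ with distinct large $j\in J_k$, then
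$$p(t)\leq2\pi\delta\sqrt R+o(1)\leq\eta,$$
and so $\psi(t)\leq C$ by~(\ref{baire}). In particular, $\psi(\delta/N_j)$
is bounded for large $j\in J_k$. Choosing $R$ indices one after another and
using Lemma~\ref{add}, we can make $\psi(t)$ exceed any number smaller than
$RL$. Hence $L\leq C/R$, and~(\ref{claim}) follows.

Now let $\delta_k$ be the largest power of $2$ not exceeding $\eta/(8k)$. By
(\ref{claim}) and Lemma~\ref{add}, we can choose $j_1<j_2<\cdots$ with
$j_k\in J_k$ so that the sums $t_k=\sum_{l\leq k}\delta_l/N_{j_l}$ satisfy
$$
N_{j_k}t_{k-1}\in\Z,\qquad
\psi(t_k)\leq\psi(t_{k-1})+C'\delta_k^2+2^{-k}.
$$
Let $t=\lim t_k$. By lower semicontinuity, $\psi(t)<\infty$. On the other
hand, $N_{j_k}t\in[\delta_k,2\delta_k]+\Z$, so
$|{\bf e}(N_{j_k}t)-1|\geq4\delta_k$. Therefore
$p(t)\geq4\sum_k\delta_k=\infty$, a contradiction.
\end{proof}

\subsection{Isometric factors without eigenvalues}
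An ergodic non-singular transformation is {\em weakly mixing} if its
eigenvalue group is trivial. It is {\em ergodic with isometric coefficients}
if every equivariant measurable map to a separable metric space equipped
with an isometry is constant. The second property implies the first
\cite{Gl-We}, and the converse is proved in \cite{Ha-Le-Si} under additional
hypotheses. The series of Proposition~\ref{series} suggests a
counterexample: it measures sums of squares, whereas a metric may see only
the largest term.

\begin{Prop}
There is a weakly mixing non-singular transformation which is not ergodic
with isometric coefficients.
\end{Prop}
\begin{proof}
Put $r_k=1+\lceil\sqrt k\,\rceil$, $n_1=1$ and $n_{k+1}=r_kn_k+1$. On
$\{0,1\}^{\N}$ consider the $\Z$-valued cocycle
$c(\om,\om')=\sum_k(\om_k-\om_k')n_k$. By Proposition~\ref{series}, the
eigenvalues of its Mackey action are the $z\in\T$ with
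$\sum_k|1-z^{n_k}|^2<\infty$. The recurrence gives
$$|1-z|/r_k\leq|1-z^{n_k}|+|1-z^{n_{k+1}}|.$$
Since $\sum_kr_k^{-2}=\infty$, the only eigenvalue is $z=1$.

For $m\in\Z$, let $\|m\|$ be the infimum of $\max_k|b_k|/r_k$ over all
finite representations $m=\sum_kb_kn_k$ with $b_k\in\Z$. This function is
symmetric and subadditive. Suppose that $m\neq0$, and that a representation
has $\max_k|b_k|/r_k\leq1/4$ and last non-zero coefficient $b_K$. Then
$$|m|\geq n_K-\frac14\sum_{k<K}n_{k+1}\geq n_K/2.$$
So $K$ is bounded in terms of $m$, while $\max_k|b_k|/r_k\geq1/r_K$. Hence
$\|m\|>0$.

Let $A$ be the completion of $\Z$ for this norm. The series
$u(\om)=\sum_k\om_kn_k$ converges in $A$, because $r_k\to\infty$. The map
$(\om,m)\mapsto m+u(\om)$ is invariant under the relation which defines the
Mackey action. It intertwines that action with the translation by $1$ on
$A$. This translation is an isometry without fixed points, so the map is not
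constant.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Aa} J. Aaronson, {\em The eigenvalues of non-singular
transformations}, Israel J. Math. 45 (1983).
\bibitem{Aa-Na} J. Aaronson, M. Nadkarni, {\em $L_\infty$ eigenvalues and
$L_2$ spectra of non-singular transformations}, Proc. London Math. Soc. 55
(1987).
\bibitem{Ch-Na} J. R. Choksi, M. G. Nadkarni, {\em The group of eigenvalues
of a rank one transformation}, Canad. Math. Bull. 38 (1995).
\bibitem{Co} A. Connes, {\em Une classification des facteurs de type III},
Ann. Sci. \'Ecole Norm. Sup. 6 (1973).
\bibitem{Co-Fe-We} A. Connes, J. Feldman, B. Weiss, {\em An amenable
equivalence relation is generated by a single transformation}, Ergodic
Theory Dynam. Systems 1 (1981).
\bibitem{Co-Ta} A. Connes, M. Takesaki, {\em The flow of weights on factors
of type III}, T\^ohoku Math. J. 29 (1977).
\bibitem{Co-Wo1} A. Connes, E. J. Woods, {\em Approximately transitive flows
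and ITPF1 factors}, Ergodic Theory Dynam. Systems 5 (1985).
\bibitem{Co-Wo2} A. Connes, E. J. Woods, {\em Hyperfinite von Neumann
algebras and Poisson boundaries of time dependent random walks}, Pacific J.
Math. 137 (1989).
\bibitem{Do-Sa} D. Dolgopyat, O. Sarig, {\em Local Limit Theorems for
Inhomogeneous Markov Chains}, Lecture Notes in Math. 2331, Springer, 2023.
\bibitem{Do-Ha} A. H. Dooley, T. Hamachi, {\em Nonsingular dynamical
systems, Bratteli diagrams and Markov odometers}, Israel J. Math. 138
(2003).
\bibitem{Du-Fr-Ma} F. Durand, A. Frank, A. Maass, {\em Eigenvalues of
minimal Cantor systems}, J. Eur. Math. Soc. 21 (2019).
\bibitem{Dy} H. A. Dye, {\em On groups of measure preserving transformations
I}, Amer. J. Math. 81 (1959).
\bibitem{El-Gi} G. A. Elliott, T. Giordano, {\em Amenable actions of
discrete groups}, Ergodic Theory Dynam. Systems 13 (1993).
\bibitem{Fu-We} H. Furstenberg, B. Weiss, {\em The finite multipliers of
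infinite ergodic transformations}, in: Lecture Notes in Math. 668, Springer,
1978.
\bibitem{Gi-Sk-Wo} T. Giordano, G. Skandalis, E. J. Woods, {\em On the
computation of invariants for ITPFI factors}, J. Operator Theory 15 (1986).
\bibitem{Gl-We} E. Glasner, B. Weiss, {\em Weak mixing properties for
non-singular actions}, Ergodic Theory Dynam. Systems 36 (2016).
\bibitem{Go-Si} V. Ya. Golodets, S. D. Sinel'shchikov, {\em Classification
and structure of cocycles of amenable ergodic equivalence relations}, J.
Funct. Anal. 121 (1994).
\bibitem{Ha-Le-Si} B. Haddock, J. Leng, C. E. Silva, {\em Nonsingular
transformations that are ergodic with isometric coefficients and not weakly
doubly ergodic}, Indag. Math. 33 (2022).
\bibitem{Ho-Me-Pa} B. Host, J.-F. M\'ela, F. Parreau, {\em Non singular
transformations and spectral analysis of measures}, Bull. Soc. Math. France
119 (1991).
\bibitem{Kr} W. Krieger, {\em On ergodic flows and the isomorphism of
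factors}, Math. Ann. 223 (1976).
\bibitem{Le-Le} M. Lema\'nczyk, E. Lesigne, {\em Ergodicity of Rokhlin
cocycles}, J. Anal. Math. 85 (2001).
\bibitem{Le-Pa} M. Lema\'nczyk, F. Parreau, {\em Lifting mixing properties
by Rokhlin cocycles}, Ergodic Theory Dynam. Systems 32 (2012).
\bibitem{Me} J.-F. M\'ela, {\em Groupes de valeurs propres des syst\`emes
dynamiques et sous-groupes satur\'es du cercle}, C. R. Acad. Sci. Paris 296
(1983).
\bibitem{Mo-Sc} C. C. Moore, K. Schmidt, {\em Coboundaries and homomorphisms
for non-singular actions and a problem of H. Helson}, Proc. London Math.
Soc. 40 (1980).
\bibitem{Na} M. G. Nadkarni, {\em Spectral Theory of Dynamical Systems},
Birkh\"auser, 1998.
\bibitem{Os} M. Osikawa, {\em Point spectra of non-singular flows}, Publ.
Res. Inst. Math. Sci. 13 (1977).
\bibitem{Ta} M. Takesaki, {\em Theory of Operator Algebras II}, Springer,
2003.
\end{thebibliography}

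\end{document}
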